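\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{THEOREM}[section]
\newtheorem{cor}[thm]{COROLLARY}
\newtheorem{defn}[thm]{DEFINITION}
\newtheorem{ex}[thm]{EXAMPLE}
\newtheorem{lemma}[thm]{LEMMA}
\newtheorem{prop}[thm]{PROPOSITION}
\newtheorem{remark}[thm]{REMARK}

\newcommand{\mQ}{{\mathbb Q}}
\newcommand{\mR}{{\mathbb R}}
\newcommand{\mT}{{\mathbb T}}
\newcommand{\mZ}{{\mathbb Z}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Int}{int}
\numberwithin{equation}{section}

\begin{document}

\title{Expanding attractors that are not modelled on any group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Expanding maps of closed manifolds are modelled on nilpotent Lie groups, by the theorem of Shub and Gromov. We show that there is no such theorem for the expanding attractors of Williams. In each dimension $n\geq2$ we construct orientable expanding attractors of codimension two whose unstable leaves are not quasi-isometric to any compactly generated locally compact group. No finite cover of such an attractor is a Cantor set bundle over a manifold, or carries a locally homogeneous metric along its leaves. Thus Williams' fibre bundle conjecture, known to be false in its literal form, cannot be repaired by passing to finite covers or by allowing other geometries. The volume of balls in the leaves grows like a power of the radius, and we show that the exponent can be arbitrarily large and need not be an integer. Among orientable attractors, neither the dimension two nor the codimension two can be lowered.
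\end{abstract}

\maketitle

\section{Introduction}

A hyperbolic attractor $\Lambda$ of a diffeomorphism is called \emph{expanding} when its topological dimension $n$ equals the dimension of its unstable manifolds. Such a space looks locally like the product of $\mR^n$ with a Cantor set, and its path components, or \emph{leaves}, are the unstable manifolds. Williams \cite{W74} presented these attractors as inverse limits of expanding immersions of branched manifolds, and conjectured that each is globally a bundle over a manifold with Cantor set fibre.

When there is no branching the picture is complete. By Shub \cite{Shub} and Gromov \cite{Gr}, every expanding map of a closed manifold is conjugate to an endomorphism of an infranilmanifold, so the associated attractor is a bundle and its leaves have the geometry of a nilpotent Lie group. Much of the branched theory points the same way. Substitution tiling spaces \cite{AP} are bundles over tori by a theorem of Sadun and Williams \cite{SW}, and orientable expanding attractors of codimension one are homeomorphic to tiling spaces by a theorem of Clark and Hunton \cite{CH}. Farrell and Jones \cite{FJ80} did find a two-dimensional counterexample to the conjecture as stated; see also \cite{FJ81}. However, as far as we know, the expanding attractors in the literature all have leaves with Euclidean or nilpotent geometry on the large scale. This leaves the branched form of the Shub--Gromov problem. Must the leaves of an expanding attractor be modelled on a nilpotent group? In particular, does Williams' conjecture become true after passing to a finite cover? We do not know of a place where these questions are set out as a formal conjecture, but compare the remark in \cite[\S1]{SW} that polynomial growth singles out the possible base of a bundle structure.

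In this paper we answer both questions in the negative, in every dimension where this is possible. For each $n\geq2$ we produce a $C^\infty$ diffeomorphism of a closed $(n+2)$-manifold with an orientable $n$-dimensional expanding attractor, no leaf of which is quasi-isometric to a finitely generated group, to a Lie group, or to any other compactly generated locally compact group (Theorem \ref{main}). Whereas the example of \cite{FJ80} rules out a bundle structure on the attractor itself, our obstruction survives finite covers, and it also rules out every locally homogeneous geometry on the leaves. Balls of radius $r$ in our leaves have volume comparable to $r^Q$. The exponent $Q$ is a topological invariant of the attractor which takes infinitely many values, non-integral ones among them (Theorem \ref{exponents}).

The construction is a twisted product of two classical attractors. The base is one-dimensional and carries a class in first cohomology that is \emph{fixed} by the dynamics. We use this class to build a bundle whose fibre is a second attractor and whose monodromy is the dynamics of that fibre. Along a leaf of the base the class has an unbounded primitive, so the fibres are stretched by unbounded amounts. The resulting leaves have large regions enclosed by narrow waists, which cannot happen in a group.

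Two ingredients are borrowed. The logarithmic oscillation caused by an eigenvalue of modulus one is familiar for substitutions; see Adamczewski \cite{Ad} and Bressaud, Bufetov and Hubert \cite{BBH}. The isoperimetric inequality we use for groups is a simple form of that of Coulhon and Saloff-Coste \cite{CSC}. We prove the versions we need. Self-similar planes with non-Euclidean geometry also arise from subdivision rules, as in the pentagonal tiling of Bowers and Stephenson \cite{BS}, whose hull was described as an inverse limit by Ramirez-Solano \cite{RS}. We are not aware that these have been realised as hyperbolic attractors, and our construction does not use them.

Section \ref{back} collects the facts we need on attractors and their leaves. In Section \ref{twist} we define twisted products and show that they are expanding attractors. Section \ref{osc} measures the oscillation of the twisting along a leaf of the base, and Section \ref{geom} converts this into information on volume growth and quasi-isometry type. The examples and their consequences are in Section \ref{examp}.

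\section{Background}\label{back}

All diffeomorphisms are $C^\infty$. By an \emph{attractor} of a diffeomorphism $h$ of a closed manifold we mean a topologically transitive hyperbolic set $\Lambda$ with a compact \emph{trapping region} $U$, so that $h(U)\subset\Int U$ and $\Lambda=\bigcap_{N\geq0}h^N(U)$. We write $E^s\oplus E^u$ for the hyperbolic splitting. An expanding attractor is \emph{orientable} if $E^u$ is. We refer to \cite{KH} for stable manifolds, local product structure and structural stability.

\begin{defn}\label{linear}
An $m$-dimensional expanding attractor $\Lambda$ of $h$ is \emph{linear}, with \emph{exponents} $\kappa_1,\dots,\kappa_m>0$, if
\begin{itemize}
\item[(i)] every leaf is dense in $\Lambda$, and
\item[(ii)] near $\Lambda$ there are closed $1$-forms $\eta_1,\dots,\eta_m$ with $h^*\eta_i=e^{\kappa_i}\eta_i$, which restrict to a basis of the dual of $E^u$ at each point of $\Lambda$.
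\end{itemize}
\end{defn}

The forms $\eta_i$ vanish on local stable manifolds, since tangent vectors to these are contracted. As the leaves are complete and $\Lambda$ is compact, integrating the $\eta_i$ gives coordinates $y_1,\dots,y_m$ that identify each leaf with $\mR^m$ in a uniformly bi-Lipschitz way.

Our supply of linear attractors is Smale's DA construction \cite{Sm,W70}. For a textbook account see \cite[\S17.2]{KH}, and for higher dimensions see \cite{GZ}.

\begin{thm}\label{DA}
Let $A\in SL(m+1,\mZ)$ be diagonalisable over $\mR$, with $m$ eigenvalues $e^{\kappa_1},\dots,e^{\kappa_m}>1$ and one eigenvalue in $(0,1)$. Let $P$ be a non-empty finite set of fixed points of $A$ on $\mT^{m+1}$. There is a diffeomorphism $h$, isotopic to $A$, for which the points of $P$ are sources and the complement of their basins is a linear attractor with exponents $\kappa_1,\dots,\kappa_m$. The complement of suitable small open balls about the points of $P$ is a trapping region.
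\end{thm}

The map $h$ is obtained by composing $A$ with a diffeomorphism that moves points only along the contracting lines of $A$. Thus the forms in Definition \ref{linear}(ii) are simply the constant eigenforms of $A$.

We next recall why the large scale geometry of a leaf is a topological invariant; compare \cite{Pl}. An expanding attractor $X$, or a finite cover of one, is covered by the interiors of finitely many boxes $D\times K$, with $D$ a closed disc and $K$ compact and totally disconnected. The sets $D\times\{k\}$ are the \emph{plaques}. Define the distance between two distinct points of a leaf to be the least number of plaques in a chain joining them.

Given a second such cover, we can cut each $D$ into finitely many cells $D'$ so small that every $D'\times\{k\}$ lies in one box of the second cover. Being path connected, it then lies in one plaque. So the quasi-isometry type of a leaf does not depend on the cover. By compactness it agrees with the type defined by any continuous leafwise Riemannian metric.

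A compactly generated locally compact group will always carry the word metric of a compact generating set. For brevity we call such a group simply a \emph{group}; this includes finitely generated groups and connected Lie groups.

\begin{lemma}\label{models}
Let $X$ be a finite cover of an expanding attractor $\Lambda$. Each leaf of $X$ is quasi-isometric to the leaf of $\Lambda$ below it. Moreover, the leaves are quasi-isometric to groups if either
\begin{itemize}
\item[(i)] $X$ is homeomorphic to a bundle over a closed manifold with totally disconnected fibre, or
\item[(ii)] for some leafwise smooth structure, $X$ has a continuous leafwise Riemannian metric that is locally homogeneous on each leaf.
\end{itemize}
\end{lemma}

\begin{proof}
Leaves of $\Lambda$ are simply connected, so each leaf $L$ of $X$ projects homeomorphically to a leaf of $\Lambda$. If we use the lifts of small boxes, the projection preserves chains of plaques. This proves the first claim.

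In case (i), $L$ is the universal cover of the base $B$. Using the boxes that lie over finitely many small discs in $B$, we see that $L$ is quasi-isometric to $\pi_1(B)$. In case (ii), $L$ is complete, simply connected and locally homogeneous, and hence homogeneous \cite{Si}. It is then quasi-isometric to its isometry group by the Milnor--\v{S}varc lemma \cite[Ch.~4]{CdH}.
\end{proof}

\section{Twisted products}\label{twist}

For this section and the next two we fix the following data.
\begin{itemize}
\item A diffeomorphism $f$ of a closed manifold $\Sigma$, with a one-dimensional linear attractor $\Lambda_0$. We write $\eta$ for its form, so that $f^*\eta=\lambda\eta$ with $\lambda>1$.
\item A smooth map $\theta\colon\Sigma\to\mR/\mZ$ such that $\theta\circ f$ is homotopic to $\theta$. Thus there is a smooth $g\colon\Sigma\to\mR$ with $\theta\circ f-\theta=g \bmod\mZ$.
\item A diffeomorphism $h$ of a closed manifold $V$, with a linear attractor $\Lambda_1$ of dimension $m\geq1$ and exponents $\kappa_1,\dots,\kappa_m$.
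\end{itemize}
We put
\[
n=m+1,\qquad H=\kappa_1+\dots+\kappa_m,\qquad S_Ng=\sum_{k=0}^{N-1}g\circ f^k.
\]

Consider the infinite cyclic cover
\[
\widetilde\Sigma=\{(x,\tau)\in\Sigma\times\mR\mid\theta(x)=\tau\bmod\mZ\},
\]
and let $M$ be the quotient of $\widetilde\Sigma\times V$ by the identification
\[
(x,\tau+1,v)\sim(x,\tau,h(v)).
\]
This is a closed manifold, fibred over $\Sigma$ with fibre $V$. Fix an integer $c\geq\|g\|_\infty+3$. The formula
\[
F(x,\tau,v)=\bigl(f(x),\,\tau+g(x),\,h^c(v)\bigr)
\]
respects the identification, and so defines a diffeomorphism of $M$.

\begin{defn}
The \emph{twisted product} is the compact $F$-invariant set $\Lambda\subset M$ of points $(x,\tau,v)$ with $x\in\Lambda_0$ and $v\in\Lambda_1$. The twisting is \emph{essential} if the restriction of $\theta$ to $\Lambda_0$ is not null-homotopic.
\end{defn}

Let $\psi_t$ be the flow along the leaves of $\Lambda_0$ that has unit speed with respect to $\eta$. It is minimal, and $f\circ\psi_t=\psi_{\lambda t}\circ f$. A \emph{height function} for an orbit $t\mapsto\psi_t(x)$ is a continuous $s\colon\mR\to\mR$ with $s(t)=\theta(\psi_tx)\bmod\mZ$. Height functions are uniformly Lipschitz, and each orbit determines its height function up to an added integer.

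\begin{thm}\label{attractor}
The twisted product $\Lambda$ is a connected, orientable, topologically mixing expanding attractor of dimension $n$, and all its leaves are dense. Each leaf is uniformly bi-Lipschitz to $\mR\times\mR^m$ with the metric
\begin{equation}\label{metric}
dt^2+\sum_{i=1}^m e^{2\kappa_is(t)}\,dy_i^2,
\end{equation}
where $s$ is a height function for the leaf of $\Lambda_0$ below it.
\end{thm}

\begin{proof}
Choose a Riemannian metric on $M$. The point $(x,\tau,v)$ is identified with $(x,\tau-j,h^jv)$, where $j=\lfloor\tau\rfloor$. So a tangent vector at this point, with components $a\in T_x\Sigma$ and $b\in T_vV$, has norm uniformly comparable to
\begin{equation}\label{norm}
|a|+|Dh^{\lfloor\tau\rfloor}b|.
\end{equation}
Under $F^N$, with $N\geq1$, the point $h^{\lfloor\tau\rfloor}v$ and the vector $Dh^{\lfloor\tau\rfloor}b$ are acted on by $h^{e_N}$, where
\[
e_N=cN+\lfloor\tau+S_Ng(x)\rfloor-\lfloor\tau\rfloor\ \geq\ 3N-1\ \geq\ 2N.
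\]
Hence $\Lambda$ is hyperbolic. Its stable and unstable bundles are the sums of those of the two factors.

Let $U_0$ and $U_1$ be trapping regions for $\Lambda_0$ and $\Lambda_1$. Let $U\subset M$ consist of the points with $x\in U_0$ and $h^{\lfloor\tau\rfloor}v\in U_1$. This set is closed, since $h(U_1)\subset U_1$. Points of $F^N(U)$ satisfy $x\in f^N(U_0)$ and $h^{\lfloor\tau\rfloor}v\in h^{2N}(U_1)$. It follows that $F(U)\subset\Int U$ and $\bigcap_NF^N(U)=\Lambda$.

The projection $\Lambda\to\Lambda_0$ is a bundle with fibre $\Lambda_1$. So $\Lambda$ is locally the product of $\mR^n$ with a Cantor set, and $\dim\Lambda=\dim E^u$. The monodromy $h$ preserves the orientation $\eta_1\wedge\dots\wedge\eta_m$, so $E^u$ is orientable.

The product of a lifted leaf of $\Lambda_0$ with a leaf of $\Lambda_1$ maps injectively to $M$, because distinct lifts of a leaf of $\Lambda_0$ are disjoint. These products are complete and tangent to $E^u$, and $F^{-1}$ permutes them and contracts them. They are therefore the unstable manifolds. In the coordinates $(t,y)$, formula \eqref{norm} and the relation $h^*\eta_i=e^{\kappa_i}\eta_i$ give \eqref{metric}.

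The closure of a leaf of $\Lambda$ contains the whole fibre over each point of a leaf of $\Lambda_0$. So every leaf is dense, and $\Lambda$ is connected. By compactness, a given non-empty open subset of $\Lambda$ meets every leafwise ball of sufficiently large radius. The image under $F^N$ of any non-empty open set contains such a ball for all large $N$. Thus $F$ is mixing on $\Lambda$.
\end{proof}

\section{Oscillation of the height}\label{osc}

An \emph{arc} is a compact segment of an orbit of $\psi$, and its length is measured by the time $t$. We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants. In this section $H$ may be any positive number. Implicit constants may depend on $H$ and on stated bounds for the lengths of arcs, but not on $N$ or on the arcs themselves.

For an arc $J$, put
\[
Z_N(J)=\int_Je^{HS_Ng}\,dt,\qquad m_N(J)=\min_JS_Ng.
\]

\begin{lemma}\label{sums}
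There are real numbers $p(H)$ and $\beta$ with the following property. For any $0<a<b$, and all arcs $J$ with length in $[a,b]$,
\[
Z_N(J)\asymp e^{Np(H)},\qquad m_N(J)=N\beta+O(1).
\]
\end{lemma}

\begin{proof}
We first compare different arcs. There is an $\ell$ such that any arc $J$ of length one is carried into any arc of length $\ell$ by holonomy along local stable manifolds. Indeed, by local product structure and compactness, this holonomy is defined on $J$ into any leaf that passes close enough to the initial point of $J$. By minimality, every long enough arc has an interior point that close, far from its ends.

The holonomy preserves length, since $\eta$ is closed and vanishes on local stable manifolds. It changes $S_Ng$ by $O(1)$, since $g$ is Lipschitz and local stable manifolds are contracted exponentially.

Now let $J$ and $J'$ have lengths in $[a,b]$, and fix $k$ with $\lambda^ka\geq\ell$. Cover $J$ by boundedly many unit arcs, and carry each into $f^kJ'$. Since $|S_Ng\circ f^k-S_Ng|\leq2k\|g\|_\infty$, we obtain $Z_N(J)\leq CZ_N(J')$ and $m_N(J')\leq m_N(J)+C$. By symmetry,
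\begin{equation}\label{compare}
Z_N(J)\asymp Z_N(J'),\qquad m_N(J)=m_N(J')+O(1).
\end{equation}

Fix a unit arc $J$, and write $Z_N=Z_N(J)$ and $m_N=m_N(J)$. Cut $J$ into arcs $J_i$ such that each $f^NJ_i$ has length in $[1,2]$. For $k<N$ the arc $f^kJ_i$ has length at most $2\lambda^{k-N}$, so $S_Ng$ varies by $O(1)$ on $J_i$. Choose $x_i\in J_i$. Using $S_{N+N'}g=S_Ng+S_{N'}g\circ f^N$ and \eqref{compare}, we find
\[
Z_{N+N'}\asymp\sum_i\lambda^{-N}e^{HS_Ng(x_i)}Z_{N'}(f^NJ_i)\asymp Z_NZ_{N'}.
\]
In the same way $m_{N+N'}=m_N+m_{N'}+O(1)$. A sequence that is additive up to a bounded error lies within a bounded distance of a linear one. Apply this to $\log Z_N$ and $m_N$, and use \eqref{compare} once more.
\end{proof}

\begin{defn}
The \emph{excess} of the twisting is the function
\[
\delta(H)=p(H)-H\beta.
\]
\end{defn}

\begin{prop}\label{height}
Let $I$ be an arc of length $r\geq1$, and let $s$ be a height function on it. Then
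\[
\int_Ie^{H(s-\min_Is)}\,dt\asymp r^{1+\delta(H)/\log\lambda}.
\]
Moreover, if $I$ is cut into three arcs of equal length, then each contains a point at which $s\leq\min_Is+O(1)$.
\end{prop}

\begin{proof}
Choose $N$ with $\lambda^N\leq r<\lambda^{N+1}$, so that $J=f^{-N}I$ has length in $[1,\lambda]$. We have $\theta\circ f^N=\theta+S_Ng\bmod\mZ$, and a height function on $J$ has bounded oscillation. Hence Lemma \ref{sums} gives
\begin{equation}\label{transfer}
s(f^Nx)-\min_Is=S_Ng(x)-N\beta+O(1)\qquad(x\in J),
\end{equation}
where we regard $s$ as a function on $I$. The integral is therefore comparable to $\lambda^Ne^{N\delta(H)}$, which is the first claim. The second follows from \eqref{transfer} and Lemma \ref{sums}, applied to the three thirds of $J$.
\end{proof}

The next result is where the topology of the twisting enters.

\begin{prop}\label{positive}
If the twisting is essential, then $\delta(H)>0$ for all $H>0$. The function $\delta$ is convex, and $\delta(H)/H$ tends to a finite limit $\Delta>0$ as $H\to\infty$.
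\end{prop}

\begin{proof}
By Lemma \ref{sums} there is a constant $C_0\geq0$ such that
\begin{equation}\label{lower}
S_Ng(x)-N\beta\geq-C_0\qquad\text{for all }x\in\Lambda_0\text{ and }N\geq0.
\end{equation}
We claim that these quantities are not bounded above. If they were, then by \eqref{transfer} the height functions would have uniformly bounded oscillation. The cocycle $(x,t)\mapsto s(t)-s(0)$ over the minimal flow $\psi$ would then be bounded. By the Gottschalk--Hedlund theorem \cite{GH}, a bounded continuous real cocycle over a minimal flow on a compact space is a coboundary. So it would equal $w(\psi_tx)-w(x)$ for some continuous $w\colon\Lambda_0\to\mR$. The map $\theta-w\bmod\mZ$ would be invariant under $\psi$, hence constant, and the twisting would not be essential.

We can therefore choose $N_0$ and a non-empty open set $W\subset\Lambda_0$ on which
\[
S_{N_0}g-N_0\beta\geq C_0+1.
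\]
By minimality and compactness there is a $\rho>0$ such that every sufficiently long arc spends a proportion at least $\rho$ of its length in $W$.

Let $J$ be a unit arc and let $N=KN_0$. For $x\in J$, let $k(x)$ be the number of $j\in\{0,\dots,K-1\}$ with $f^{jN_0}x\in W$. The orbit segment of $x$ of length $N$ consists of the $k(x)$ corresponding blocks of length $N_0$, together with at most $k(x)+1$ other segments. Applying \eqref{lower} to the latter gives
\[
S_Ng(x)-N\beta\geq k(x)(C_0+1)-(k(x)+1)C_0=k(x)-C_0.
\]
The arcs $f^{jN_0}J$ are long for all but boundedly many $j$, and $f$ multiplies length by a constant. So $\int_Jk\,dt\geq\rho K-O(1)$. Jensen's inequality now yields
\[
\log Z_N(J)-HN\beta\geq H\bigl(\rho K-O(1)\bigr),
\]
and hence $\delta(H)\geq H\rho/N_0$.

Finally, $\log Z_N(J)$ is convex in $H$ by H\"older's inequality, so $\delta$ is convex. Since $\delta(H)\leq2\|g\|_\infty H$, the limit $\Delta$ exists and is finite.
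\end{proof}

\section{The geometry of the leaves}\label{geom}

We return to $H=\sum\kappa_i$, and give a leaf $L$ of the twisted product the metric \eqref{metric}. Its volume form is $e^{Hs(t)}\,dt\,dy$. Since $s$ is Lipschitz, balls of any fixed radius have volume bounded above and below by positive constants.

\begin{thm}\label{growth}
Every ball of radius $r\geq1$ in $L$ has volume $\asymp r^Q$, where
\[
Q=n+\frac{\delta(H)}{\log\lambda}.
\]
\end{thm}

\begin{proof}
We may assume that $r\geq3$ and that the centre is $(t_0,0)$. For an interval $I$ and a number $a>0$, put
\[
B(I,a)=\bigl\{(t,y)\mid t\in I,\ |y_i|\leq a\,e^{-\kappa_i\min_Is}\text{ for all }i\bigr\}.
\]
This box has volume $(2a)^m\int_Ie^{H(s-\min_Is)}\,dt$.

The ball is contained in $B([t_0-r,t_0+r],r)$. It contains $B(I,r/3m)$ for $I=[t_0-r/6,t_0+r/6]$. To reach a point of this last box, move horizontally to a minimum of $s$ on $I$, change the $y$ coordinates there, and move horizontally again. By Proposition \ref{height}, both boxes have volume $\asymp r^Q$.
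\end{proof}

To exclude groups we use an isoperimetric inequality. We write $\partial_RE$ for the $R$-neighbourhood of the boundary of a set $E\subset L$.

\begin{lemma}\label{iso}
If $L$ is quasi-isometric to a group, then there are constants $C$ and $R$ such that every compact $E\subset L$ satisfies
\begin{equation}\label{isoeq}
\vol E\leq C\,(1+\diam E)\,\vol\partial_RE.
\end{equation}
\end{lemma}

\begin{proof}
Let $q\colon L\to G$ be a quasi-isometry to a group. Let $S$ be a compact symmetric generating neighbourhood of the identity, and let $\mu$ be a left Haar measure. We first show that bounded Borel sets $Y\subset G$ satisfy
\begin{equation}\label{group}
\mu(Y)\leq C\,(1+\diam Y)\,\sup_{\sigma\in S}\mu(Y\sigma\setminus Y).
\end{equation}
If $G$ is not unimodular, then right translation by some $\sigma\in S$ multiplies $\mu$ by a constant greater than one, and \eqref{group} follows.

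If $G$ is unimodular, choose $\gamma=\sigma_1\cdots\sigma_k$ of word length $k=1+\diam Y$. This is possible since $G$ is unbounded. Then $Y\gamma$ is disjoint from $Y$, and right invariance gives
\[
\mu(Y)=\mu(Y\gamma\setminus Y)\leq\sum_{i=1}^k\mu(Y\sigma_i\setminus Y).
\]

We now transfer \eqref{group} to $L$. Let $\Gamma$ be a maximal $D$-separated subset of $L$, with $D$ so large that the points $q(z)$, for $z\in \Gamma$, are at mutual distance at least three. We can partition $G$ into Borel sets $G_z$ with $q(z)S\subset G_z\subset q(z)S^{D'}$, for a fixed $D'$. Their measures are bounded above and below.

Take $Y=\bigcup_{z\in \Gamma\cap E}G_z$. If $Y\sigma\setminus Y$ meets $G_z$, then $z$ lies outside $E$ and within a bounded distance $R'$ of $E$. So $z\in\partial_{R'}E$, and \eqref{group} gives
\[
\#(\Gamma\cap E)\leq C\,(1+\diam E)\,\#(\Gamma\cap\partial_{R'}E).
\]
Every point of $E$ lies in $\partial_DE$ or within distance $D$ of $\Gamma\cap E$. The balls of radius $D/2$ about the points of $\Gamma$ are disjoint. The bounds on the volumes of balls now give \eqref{isoeq} with $R=R'+D$.
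\end{proof}

\begin{thm}\label{dichotomy}
If the twisting is essential, then no leaf of $\Lambda$ is quasi-isometric to a group. Otherwise every leaf is bi-Lipschitz to $\mR^n$.
\end{thm}

\begin{proof}
If $\theta$ lifts to a real function on $\Lambda_0$, then the height functions are bounded and \eqref{metric} is bi-Lipschitz to the Euclidean metric.

Suppose then that the twisting is essential. Apply the second part of Proposition \ref{height} to the first and last thirds of a long interval. We obtain intervals $I=[t_1,t_2]$, of arbitrarily large length $r$, such that the function $u=s-\min_Is$ satisfies $u(t_1),u(t_2)\leq C_1$ for a constant $C_1$ independent of $r$. After rescaling the coordinates $y_i$, the metric on $L$ is $dt^2+\sum e^{2\kappa_iu(t)}dy_i^2$. Put
\[
E=I\times[0,r]^m,\qquad \Phi=\frac1r\int_Ie^{Hu}\,dt.
\]
By Propositions \ref{height} and \ref{positive}, $\Phi\to\infty$ as $r\to\infty$. Any two points of $E$ can be joined by way of a level at which $u=0$. Hence
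\[
\diam E\leq(2+\sqrt m)\,r,\qquad\vol E=r^{m+1}\Phi.
\]

Fix $R$, and let $C$ denote constants independent of $r$. As $u$ is Lipschitz, a point $(t,y)$ of $\partial_RE$ has all its coordinates $y_i$ in $[-C,r+C]$, and it is of one of two kinds.
\begin{itemize}
\item[(a)] The coordinate $t$ is within $R$ of $t_1$ or $t_2$. Here $u$ is bounded, so these points have total volume at most $Cr^m$.
\item[(b)] We have $t\in I$, and some $y_i$ is within $Ce^{-\kappa_iu(t)}$ of $0$ or $r$. With $\kappa=\min_i\kappa_i$, these points have total volume at most
\[
Cr^{m-1}\int_Ie^{(H-\kappa)u}\,dt\leq Cr^m\Phi^{1-\kappa/H},
\]
by H\"older's inequality.
\end{itemize}
If $L$ were quasi-isometric to a group, Lemma \ref{iso} would therefore give $\Phi\leq C(1+\Phi^{1-\kappa/H})$. This is false for large $r$.
\end{proof}

\section{Examples and applications}\label{examp}

It remains to exhibit an essential twisting. This can be done on a surface.

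\begin{ex}\label{base}
A base of genus three
\end{ex}

The matrix $\left(\begin{smallmatrix}3&2\\1&1\end{smallmatrix}\right)$ has eigenvalues $2\pm\sqrt3$ and two fixed points on $\mT^2$. Apply Theorem \ref{DA} at both of them. We obtain a diffeomorphism $f$ with a one-dimensional linear attractor $\Lambda_0$, whose trapping region $U_0$ is the complement of two open discs.

Modify $f$ inside these discs so that it is the identity near the two fixed points. This has no effect on $U_0$. Remove two smaller open discs from the region where $f$ is the identity, and call the resulting compact surface $\Sigma_0$. There is an exact sequence
\[
0\longrightarrow H^1(\mT^2;\mQ)\longrightarrow H^1(\Sigma_0;\mQ)\longrightarrow\mQ\longrightarrow0,
\]
in which the last map is evaluation on one boundary circle. The map $f^*$ has no eigenvalue one on the left-hand term, and acts trivially on the right-hand term. So $f^*$ fixes a class $\xi\in H^1(\Sigma_0;\mZ)$ that is non-zero on a boundary circle.

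Let $\Sigma$ be the double of $\Sigma_0$, a closed surface of genus three, and extend $f$ to it by symmetry. The folding map $\Sigma\to\Sigma_0$ commutes with $f$, so the pull-back of $\xi$ is fixed by $f^*$. Represent this class by a smooth map $\theta\colon\Sigma\to\mR/\mZ$. Then $\theta\circ f$ is homotopic to $\theta$.

We check that this twisting is essential. If $\theta$ lifted to a real function on $\Lambda_0$, it would do so on a neighbourhood of $\Lambda_0$, and hence on $f^N(U_0)$ for some $N$. But $\theta\circ f^N$ is homotopic to $\theta$, which has non-zero degree on a boundary circle of $U_0$.

\begin{ex}\label{fibres}
Fibres of every dimension
\end{ex}

Take a totally real number field of degree $m+1$, with embeddings $\sigma_0,\dots,\sigma_m$. By Dirichlet's unit theorem, the logarithms of its totally positive units form a lattice of rank $m$. Infinitely many of these units $\epsilon$ satisfy the open cone condition
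\[
\sigma_0(\epsilon)<1,\qquad\sigma_i(\epsilon)>1\quad(1\leq i\leq m).
\]
Multiplication by such a unit on the ring of integers is a matrix to which Theorem \ref{DA} applies. It gives a linear attractor of dimension $m$ in $\mT^{m+1}$, with $H=-\log\sigma_0(\epsilon)$.

For each $m$ we can find two such attractors whose values of $H$ have irrational ratio. For $m\geq2$, take two multiplicatively independent units in the cone. For $m=1$, take the eigenvalues $2+\sqrt3$ and $(3+\sqrt5)/2$, which lie in different quadratic fields.

\begin{thm}\label{main}
For every $n\geq2$ there is a $C^\infty$ diffeomorphism of a closed $(n+2)$-manifold with a connected, orientable, topologically mixing expanding attractor $\Lambda$ of dimension $n$ such that:
\begin{itemize}
\item[(i)] no leaf of $\Lambda$ is quasi-isometric to a compactly generated locally compact group;
\item[(ii)] no finite cover of $\Lambda$ is homeomorphic to a bundle over a closed manifold with totally disconnected fibre;
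\item[(iii)] no finite cover of $\Lambda$ carries a continuous leafwise Riemannian metric that is locally homogeneous on the leaves.
\end{itemize}
The manifold can be taken to be a bundle with fibre $\mT^n$ over the surface of genus three. Every $C^1$-small perturbation of the diffeomorphism has an attractor with the same properties.
\end{thm}

\begin{proof}
Form the twisted product of Example \ref{base} with an attractor from Example \ref{fibres} of dimension $m=n-1$. By Theorem \ref{attractor} it is an expanding attractor of the stated kind. Theorem \ref{dichotomy} gives (i), and then Lemma \ref{models} gives (ii) and (iii). These properties depend only on the topology of $\Lambda$, so the last claim follows from the structural stability of hyperbolic sets.
\end{proof}

In particular, no finite cover of $\Lambda$ is a tiling space of finite local complexity. Part (iii) also excludes flat leaves with rotational holonomy, and leaves modelled on a nilpotent Lie group.

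\begin{thm}\label{exponents}
For every $n\geq2$, the attractors in Theorem \ref{main} can be chosen so that leafwise balls of radius $r\geq1$ have volume $\asymp r^Q$, with $Q$ arbitrarily large and not an integer.
\end{thm}

\begin{proof}
Keep the base of Example \ref{base}, and replace the diffeomorphism $h$ of the fibre by $h^k$. This replaces $H$ by $kH$, so by Theorem \ref{growth} the exponent becomes
\[
Q_k=n+\frac{\delta(kH)}{\log\lambda}.
\]
By Proposition \ref{positive}, $\delta$ is convex with asymptotic slope $\Delta>0$. Hence $Q_k\to\infty$, and
\[
Q_{k+1}-Q_k\longrightarrow\frac{\Delta H}{\log\lambda}.
\]
If $Q_k$ is an integer for all large $k$, this limit is a positive integer. The numbers $\Delta$ and $\lambda$ depend only on the base. So this cannot happen for both of two fibres whose values of $H$ have irrational ratio, and Example \ref{fibres} provides such a pair.
\end{proof}

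\begin{cor}
For each $n\geq2$ there are infinitely many attractors as in Theorem \ref{main}, no two of which have homeomorphic finite covers.
\end{cor}

\begin{proof}
In spaces whose balls of each fixed radius have volume bounded above and below, the exponent of volume growth is a quasi-isometry invariant. By Lemma \ref{models} and the discussion before it, $Q$ is therefore unchanged by homeomorphisms and by finite covers.
\end{proof}

\begin{remark}{\em
Neither the dimension nor the codimension in Theorem \ref{main} can be reduced. An orientable expanding attractor of dimension one is a Cantor set bundle over the circle; see \cite[\S1]{SW}. An orientable expanding attractor of codimension one is homeomorphic to a tiling space \cite{CH}, and so is a bundle over a torus \cite{SW}.
}\end{remark}

\end{document}
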